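\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[parfill]{parskip}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\zz}{\mathbf{z}}

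\title{Simple zeros of the zeta functions of cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\section{Introduction}
\label{section:introduction}

The Dedekind zeta function of a cubic field $K$ factors as
\begin{equation}
  \label{eq:factor}
  \zeta_K(s)=\zeta(s)L_K(s),
\end{equation}
where $L_K(s)$ is an entire $L$-function of degree two. All the non-real zeros of $\zeta_K(s)$ are expected to be simple. We prove that, apart from finitely many fields $K$, infinitely many of them are. Since $\zeta(s)$ has plenty of simple zeros, the problem is to show that $L_K(s)$ does not vanish at too many of these. We treat it for a class of functions of degree two which we now describe.

By a ``constituent'' $f$ we mean either a primitive non-principal Dirichlet character, of degree $d=1$, or a cuspidal newform of any level and nebentypus, of degree $d=2$. The newform may be holomorphic of weight at least one, or a Maass form of weight zero. We require it to satisfy the Ramanujan conjecture at every place, which in the holomorphic case is a theorem of Deligne and of Deligne and Serre. Thus for $\Re s>1$
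\begin{equation}
  \label{eq:euler}
  L(s,f)=\sum_n\lambda_f(n)n^{-s}=\prod_p\prod_{\nu\le d}\left(1-\alpha_{f,\nu}(p)p^{-s}\right)^{-1},\qquad |\alpha_{f,\nu}(p)|\le1.
\end{equation}
We write $\mu_f(m)$ for the coefficients of $1/L(s,f)$. Both $\lambda_f$ and $\mu_f$ are bounded by the divisor function $\tau$.

The function $L(s,f)$ is entire, it has polynomial growth in vertical strips, and $L(s,f)=X_f(s)L(1-s,\overline f)$. Let $q_f$ be the conductor. For $s=\frac12+it$ with $t$ large, Stirling's formula gives
\begin{equation}
  \label{eq:stirling1}
  X_f(s)=\omega_f\,q_f^{-it}\left(\frac{t}{2\pi e}\right)^{-idt}\left\{1+O(t^{-1})\right\}
\end{equation}
with a constant $\omega_f$ of modulus one, and
\begin{equation}
  \label{eq:stirling2}
  X_f(s+z)=X_f(s)\left(q_f(t/2\pi)^d\right)^{-z}\left\{1+O\left((1+|z|)^2t^{-1}\right)\right\}
\end{equation}
if $|\Re z|\le1$ and $|z|\le\sqrt t$.

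Distinct constituents are orthogonal over the primes. Precisely, if $f,f'$ have the same degree, then there is a constant $c(f,f')$ such that
\begin{equation}
  \label{eq:primes}
  \sum_p\lambda_f(p)\overline{\lambda_{f'}(p)}\,p^{-1-z}=\mathbf 1_{f=f'}\log\frac1z+c(f,f')+o(1)
\end{equation}
as $z\to0$ in $\Re z>0$. Indeed, the sum differs from $\log L(1+z,f\times\overline{f'})$ by a function which is holomorphic at $z=0$. The Dirichlet or Rankin--Selberg $L$-function $L(s,f\times\overline{f'})$ has a simple pole at $s=1$ if $f=f'$, and otherwise it is holomorphic and non-zero there (see \cite{Sh} for the non-vanishing).

\begin{definition}
  An $L$-function is ``admissible'' if it is either $L(s,f)$ for one constituent of degree two, or $L(s,\chi)L(s,\chi')$ for two distinct constituents of degree one. Two admissible functions are ``disjoint'' if they have no constituent in common.
\end{definition}

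The functions $L_K(s)$ are admissible. If $K$ is cyclic, then $L_K(s)=L(s,\chi)L(s,\overline\chi)$ with $\chi$ of order three. Otherwise $L_K(s)$ is the Artin $L$-function of the two-dimensional irreducible representation of $S_3$. This is induced from a character of a quadratic field, so by the work of Hecke and Maass it belongs to a newform of weight one or to a Maass newform of eigenvalue $1/4$ (see \S12 of \cite{JL}). In both cases each constituent determines the normal closure of $K$, hence $K$ up to isomorphism. Therefore non-isomorphic cubic fields have disjoint functions $L_K(s)$.

Throughout, fields are counted up to isomorphism, $T$ is large, and
\[\Lc=\log T,\qquad \eta=1/400,\qquad e(x)=e^{2\pi ix}.\]
We work with finitely many $L$-functions at a time and keep them fixed as $T\to\infty$. The implied constants, the rate of decay in $o(1)$ and the meaning of ``large'' may depend on these functions. A constant which does not is called absolute.

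\section{Statement of Results}
\label{section:results}

For a number field $K$ of degree $n$ let $N_K(T)$ count with multiplicity the zeros $\rho=\beta+i\gamma$ of $\zeta_K(s)$ with $0<\gamma\le T$, so that
\begin{equation}
  \label{eq:count}
  N_K(T)\sim\frac{n}{2\pi}T\log T.
\end{equation}
Let $N_K^*(T)$ count those among them which are simple and lie on the critical line. Our principal theorem is unconditional.

\begin{theorem}\label{thm:cubic}
  There are absolute constants $c>0$ and $J_0$ with the following property. Let $\Kc$ be any finite set of cubic fields and let $T\ge T_0(\Kc)$. Then
  \begin{equation}
    \label{eq:main}
    N_K^*(T)\ge c\,N_K(T)
  \end{equation}
  for all $K\in\Kc$ with at most $J_0$ exceptions.
\end{theorem}

In particular there cannot be $J_0+1$ fields for which \eqref{eq:main} fails for all large $T$. This gives

\begin{corollary}\label{cor:cubic}
  Every cubic field $K$, with at most $J_0$ exceptions, satisfies
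  \begin{equation}
    \label{eq:limsup}
    \limsup_{T\to\infty}\frac{N_K^*(T)}{N_K(T)}\ge c.
  \end{equation}
  Hence $\zeta_K(s)$ has infinitely many simple zeros on the critical line for all but finitely many cubic fields.
\end{corollary}

\begin{remarks*}
  For the rational field a positive proportion of simple critical zeros follows from Levinson's method \cite{Le}, as Heath-Brown \cite{HB} and Selberg observed. The proportion was raised to $2/5$ by Conrey \cite{C} and is now known to exceed $2/3$, see \cite{AF}. For quadratic fields Conrey, Ghosh and Gonek \cite{CGG1} found $\gg T^{6/11}$ simple zeros up to height $T$, and Wu and Zhao \cite{WZ} improved this to $T^{6/7-\varepsilon}$. A positive proportion was obtained in \cite{CGG2} on the Riemann Hypothesis. For simple zeros of primitive $L$-functions of degree two see \cite{CG}, \cite{B}, \cite{dF}.

  As far as we know, the existence of infinitely many non-real simple zeros had not been established for any field of degree greater than two, even on the Grand Riemann Hypothesis. For instance, in their study of abelian fields under that hypothesis, de Laat, Rolen, Tripp and Wagner \cite{dL} have only the trivial lower bound for the number of simple zeros in degrees three and four.

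  Our result has two limitations. The exceptional fields presumably do not exist, but we bound only their number, so we cannot name a field for which \eqref{eq:limsup} holds. Also, the exceptions in Theorem \ref{thm:cubic} might change with $T$, and for this reason \eqref{eq:limsup} is an upper limit. On average over any $2J_0$ or more fields the lower limit is at least $c/2$.
\end{remarks*}

The argument can be repeated, and then it reaches some fields of larger degree.

\begin{theorem}\label{thm:quartic}
  All but finitely many quadratic fields $k$ have the following property. For all but finitely many quartic fields $K\supset k$, and for all but finitely many normal sextic fields $K\supset k$ with Galois group $S_3$, we have
  \[\limsup_{T\to\infty}N_K^*(T)/N_K(T)>0.\]
\end{theorem}

Both theorems come from a statement about non-vanishing at prescribed points, in which nothing is assumed about the arithmetic nature of the points.

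\begin{definition}
  A set $\Sc\subset[T,2T]$ is ``spaced'' if $|t-t'|\ge1/\log T$ for all distinct $t,t'\in\Sc$.
\end{definition}

\begin{theorem}\label{thm:points}
  There are absolute constants $c_0,C_0>0$ with the following property. Let $L_1,\dots,L_J$ be pairwise disjoint admissible functions and let $T\ge T_0(L_1,\dots,L_J)$. Let $\delta>0$ and let $\Sc\subset[T,2T]$ be a spaced set with $|\Sc|\ge\delta T\log T$. Then
  \begin{equation}
    \label{eq:points}
    \left|\left\{t\in\Sc:\ L_j(\tfrac12+it)\ne0\right\}\right|\ge c_0\,\delta^2\,T\log T
  \end{equation}
  for all $j$ with at most $C_0/\delta$ exceptions.
\end{theorem}

We record two more consequences.

\begin{corollary}\label{cor:products}
  For all but finitely many holomorphic newforms $f$ (of all weights, levels and characters together), the function $\zeta(s)L(s,f)$ has $\gg T\log T$ simple critical zeros up to height $T$, for a sequence of $T$ tending to infinity. For every $n$ the same is true of some product of $n$ Dirichlet $L$-functions with distinct primitive characters.
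\end{corollary}

\section{Orthogonality of Mollified $L$-functions}
\label{section:method}

The usual ways of finding simple zeros meet serious obstacles in degree three. Levinson's method would need a mollified mean square of $\zeta_K(s)$, which is comparable with the sixth moment of $\zeta(s)$. Pair correlation bounds the average multiplicity for an abelian field of degree $n$ by about $n+1/3$ (see \cite{dL}), whereas a bound below $2$ is required. The method of \cite{CGG1}, \cite{CGG2} sums $\zeta_K'(\rho)$ over the zeros of $\zeta(s)$, and we do not know how to evaluate this sum for a cubic field.

We keep from Conrey, Ghosh and Gonek the idea of searching among the simple zeros of $\zeta(s)$, but we evaluate no sum over zeros. A mollified $L$-function $F$ has mean value one and bounded mean square. If it vanishes on most of a large spaced set $\Sc$, then $F-1$ has a large component along the characteristic function of $\Sc$. We shall see that for disjoint $L$-functions the differences $F-1$ behave like orthogonal vectors, so only boundedly many of them can have a large component in one direction. This way of counting exceptions is familiar from the large sieve. For other uses of the independence of $L$-functions in the study of zeros see \cite{BH}, \cite{BP}, and for mollification along arithmetic progressions see \cite{LR}.

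Fix a smooth real function $g$ on $\R$ with $g(0)=1$ and $g(x)=0$ for $x\ge\eta$. To a constituent $f$ we attach the mollifier
\begin{equation}
  \label{eq:mollifier}
  M(t;f)=\sum_m\mu_f(m)\,g\left(\frac{\log m}{\Lc}\right)m^{-\frac12-it}.
\end{equation}
We put
\begin{equation}
  \label{eq:F}
  F_j(t)=L_j(\tfrac12+it)\prod_fM(t;f),
\end{equation}
where $f$ runs over the constituents of $L_j$. Most of the paper is devoted to the next inequality.

\begin{proposition}\label{prop:sieve}
  Let $L_1,\dots,L_J$ be pairwise disjoint admissible functions and let $T\ge T_0(L_1,\dots,L_J)$. For every spaced set $\Sc\subset[T,2T]$ and all complex numbers $c_j$ we have
  \begin{equation}
    \label{eq:sieve}
    \sum_{t\in\Sc}\Big|\sum_{j\le J}c_j\left(F_j(t)-1\right)\Big|^2\le C\,T\Lc\sum_{j\le J}|c_j|^2,
  \end{equation}
  where $C$ is an absolute constant.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{thm:points}]
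  Put $u_j=\sum_{t\in\Sc}(F_j(t)-1)$ and take $c_j=\overline u_j$. By Cauchy's inequality and \eqref{eq:sieve},
  \[\Big(\sum_j|u_j|^2\Big)^2=\Big|\sum_{t\in\Sc}\sum_jc_j(F_j(t)-1)\Big|^2\le C\,|\Sc|\,T\Lc\sum_j|u_j|^2.\]
  Thus $\sum_j|u_j|^2\le C|\Sc|T\Lc\le C\delta^{-1}|\Sc|^2$, and there are at most $4C/\delta$ indices $j$ with $|u_j|>|\Sc|/2$. For any other $j$ we have
  \[\Big|\sum_{t\in\Sc}F_j(t)\Big|\ge\frac{|\Sc|}{2}\ge\frac{\delta}{2}T\Lc.\]
  On the other hand $|\Sc|\le2T\Lc$, so \eqref{eq:sieve} with a single non-zero coefficient gives
  \[\sum_{t\in\Sc}|F_j(t)|^2\le(4+2C)T\Lc.\]
  By Cauchy's inequality $F_j(t)\ne0$ for at least $\delta^2T\Lc/(16+8C)$ points of $\Sc$, and at these points $L_j(\frac12+it)\neq0$.
\end{proof}

In proving \eqref{eq:sieve} we may treat the two kinds of admissible functions separately, at the cost of doubling $C$. So in Sections \ref{section:partition}--\ref{section:diagonal} and \ref{section:offdiagonal}--\ref{section:completing} we suppose that
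\begin{equation}
  \label{eq:kind}
  L_j(s)=\prod_{\nu\le r}L(s,f_{j\nu}),
\end{equation}
where all the $f_{j\nu}$ have the same degree $d$, and $(r,d)=(1,2)$ or $(2,1)$. The $rJ$ constituents $f_{j\nu}$ are pairwise distinct. We write $q_{j\nu}$ for their conductors.

\section{A Partition of $F_j(t)$}
\label{section:partition}

We split each $L(s,f)$ into two Dirichlet polynomials whose weights vary smoothly on the scale $\log n/\log T$. The parts will be estimated separately, so the root factor never has to be integrated. In both respects we follow Sections 4 and 5 of Conrey and Iwaniec \cite{CI}.

Fix a smooth real function $a(x)$ equal to $1$ for $x\le d/2$ and to $0$ for $x\ge d/2+\eta$. Put
\[b(x)=1-a(d-x),\qquad b_y(x)=b(x-y),\]
and let $\Wc$ be the set of functions $b_y$ and $b_y'$ with $|y|\le\eta$. Like $a$, these vanish for $x\ge d/2+\eta$, and their derivatives of any given order are bounded by an absolute constant. For $w=a$ or $w\in\Wc$ define
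\begin{equation}
  \label{eq:A}
  A(t;f,w)=\sum_n\lambda_f(n)\,w\left(\frac{\log n}{\Lc}\right)n^{-\frac12-it}.
\end{equation}
Summing the absolute values of the terms we get
\begin{equation}
  \label{eq:trivial}
  A(t;f,w)\ll T^{d/4+\eta},\qquad M(t;f)\ll T^{\eta}.
\end{equation}

Consider the entire function
\[\phi(z)=-\int a'(x)T^{xz}dx.\]
It has $\phi(0)=1$ and decays rapidly in vertical strips. For $u>0$ we have
\begin{equation}
  \label{eq:mellin}
  \frac1{2\pi i}\int_{(\sigma)}\phi(z)u^{-z}\frac{dz}{z}=
  \begin{cases}
    a(\log u/\Lc)&\text{if }\sigma>0,\\
    a(\log u/\Lc)-1&\text{if }\sigma<0.
  \end{cases}
\end{equation}
Let $s=\frac12+it$ with $T\le t\le2T$. We insert \eqref{eq:mellin} with $\sigma=1$ into \eqref{eq:A}, move to the line $\sigma=-\frac12-\eta$ and use the functional equation. This yields
\begin{equation}
  \label{eq:shift}
  A(t;f,a)=L(s,f)+\frac1{2\pi i}\int_{(-\frac12-\eta)}X_f(s+z)L(1-s-z,\overline f)\phi(z)\frac{dz}{z}.
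\end{equation}
On the new line the Dirichlet series for $L(1-s-z,\overline f)$ converges absolutely, $X_f(s+z)$ is bounded by a power of $T+|z|$, and partial integration gives
\[\phi(z)\ll T^{-\frac d2(\frac12+\eta)}|z|^{-B}\quad\text{for every }B>0.\]
We replace $X_f(s+z)$ by the main term of \eqref{eq:stirling2}. The range $|z|>\sqrt t$ is negligible both before and after this change, so the error is
\[\ll T^{d(\frac12+\eta)}\,T^{-\frac d2(\frac12+\eta)}\,T^{-1}\le T^{-\frac12+\eta}.\]
By \eqref{eq:mellin} the integral term in \eqref{eq:shift} then becomes $-X_f(s)\overline{A(t;f,b_y)}$, where $y$ is defined by $T^{d+y}=q_f(t/2\pi)^d$. Finally we apply \eqref{eq:stirling1} and \eqref{eq:trivial}. With the notation
\[\Theta(t)=\left(\frac{t}{2\pi e}\right)^{-idt},\qquad y(t)=\frac d\Lc\log\frac{t}{2\pi T}\]
we arrive at

\begin{lemma}\label{lemma:afe}
  For $T\le t\le2T$ we have
  \[L(\tfrac12+it,f)=A(t;f,a)+\omega_f\,\Theta(t)\,q_f^{-it}\,\overline{A(t;f,b_y)}+O\left(T^{-\frac12+\eta}\right)\]
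  with $y=y(t)+\log q_f/\Lc$.
\end{lemma}

Note that $\Theta(t)$ and $y(t)$ are common to all our constituents. We take $T$ so large that $|y(t)|$ and all the numbers $\log q_{j\nu}/\Lc$ are at most $\eta/2$.

Let $I\subset\{1,\dots,r\}$. By a ``polynomial of type $(j,I)$'' we mean a product
\begin{equation}
  \label{eq:type}
  P(t)=\prod_{\nu\le r}M(t;f_{j\nu})\prod_{\nu\notin I}A(t;f_{j\nu},a)\prod_{\nu\in I}q_{j\nu}^{-it}\,\overline{A(t;f_{j\nu},w_\nu)}
\end{equation}
with weights $w_\nu\in\Wc$ which do not depend on $t$. For $|y|\le\eta/2$ let $P_{jI}(t,y)$ be the one with $w_\nu=b_{y+\log q_{j\nu}/\Lc}$. Multiplying out \eqref{eq:F} by means of Lemma \ref{lemma:afe}, and estimating the error terms by \eqref{eq:trivial}, we obtain

\begin{corollary}\label{cor:partition}
  For $T\le t\le2T$ we have
  \[F_j(t)=\sum_{I}\omega_{jI}\,\Theta(t)^{|I|}\,P_{jI}(t,y(t))+O\left(T^{-1/5}\right),\]
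  where the $\omega_{jI}$ are constants of modulus one and $\omega_{j\emptyset}=1$.
\end{corollary}

\section{Reducing to Mean Values}
\label{section:meanvalues}

Fix a smooth function $\Phi\ge0$ with compact support in $(0,\infty)$ and with integral one, which is positive on $[\frac12,3]$. Put
\[\langle P,P'\rangle=\frac1T\int\Phi\left(\frac tT\right)P(t)\overline{P'(t)}\,dt,\qquad \Psi(u)=\int\Phi(t)e^{-iut}dt.\]
Let $e_I=1$ if $I$ is empty and $e_I=0$ otherwise.

\begin{proposition}\label{prop:mean}
  Fix $I$, and for each $j$ let $P_j$ be a polynomial of type $(j,I)$. Uniformly in the weights we have
  \begin{align}
    \label{eq:same}
    \langle P_j,P_j\rangle&\le C_1+o(1),\\
    \label{eq:different}
    \langle P_i,P_j\rangle&=e_I+o(1)\qquad\text{if }i\ne j,
  \end{align}
  where $C_1$ is an absolute constant.
\end{proposition}

In this section we show that Proposition \ref{prop:mean} implies Proposition \ref{prop:sieve}. We normalize the coefficients by $\sum|c_j|^2=1$.

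If $I$ is empty, then $P_j$ is an ordinary Dirichlet polynomial with first coefficient one. By the rapid decay of $\Psi$ it satisfies $\langle P_j,1\rangle=1+o(1)$. Therefore, for every $I$, the Gram matrix of the functions $P_j-e_I$ has diagonal entries at most $C_1+o(1)$, while its other entries are $o(1)$. Since $J$ is fixed, the polynomial $G=\sum_jc_j(P_j-e_I)$ satisfies
\begin{equation}
  \label{eq:gram}
  \langle G,G\rangle\le C_1+1
\end{equation}
for large $T$.

We pass to the sum over $\Sc$ by the classical argument of Plancherel and P\'olya. The function $G(t)$ is a finite combination of exponentials $e^{i\theta t}$ with $|\theta|\le2\Lc$, and $|G(t)|\le T$ for all real $t$ by \eqref{eq:trivial}. Fix a Schwartz function $\kappa$ with $\int\kappa(v)e^{i\theta v}dv=1$ for $|\theta|\le2$. Then $G(t)=\int G(t+v/\Lc)\kappa(v)dv$, whence
\[|G(t)|^2\le\|\kappa\|_1\,\Lc\int|G(x)|^2\,|\kappa(\Lc(x-t))|\,dx.\]
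As $\Sc$ is spaced, the sum of $|\kappa(\Lc(x-t))|$ over $t\in\Sc$ is bounded by an absolute constant. Outside the segment $T/2\le x\le3T$ it is $O((T+|x|)^{-10})$. Thus \eqref{eq:gram} gives
\begin{equation}
  \label{eq:discrete}
  \sum_{t\in\Sc}\Big|\sum_jc_j(P_j(t)-e_I)\Big|^2\le C_2\,T\Lc
\end{equation}
with $C_2$ absolute.

It remains to allow for the dependence of the weights on $t$. Put
\[G_I(t,y)=\sum_jc_j\,\omega_{jI}\left(P_{jI}(t,y)-e_I\right).\]
By Corollary \ref{cor:partition}, for large $T$ and $t\in\Sc$,
\[\Big|\sum_jc_j(F_j(t)-1)\Big|\le1+\sum_I\Big(|G_I(t,0)|+\int_{-\eta/2}^{\eta/2}\Big|\frac{\partial}{\partial y}G_I(t,y)\Big|\,dy\Big).\]
The estimate \eqref{eq:discrete} applies to $G_I(t,0)$. For each fixed $y$ the derivative is a sum of $|I|\le2$ expressions to which it also applies, because differentiation turns one weight $b_y$ into $-b_y'$. There are at most four sets $I$, so Minkowski's inequality gives \eqref{eq:sieve} with an absolute constant.

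\section{The Diagonal Terms}
\label{section:diagonal}

We begin the proof of Proposition \ref{prop:mean}. Fix $I$ and two indices $i,j$, which may be equal. On multiplying out $P_i(t)\overline{P_j(t)}$ we get a sum over $4r$ variables $n_v$. Each of them belongs to a constituent $f_v$ and has a weight $w_v$, which is $g$, $a$ or a member of $\Wc$.

We call $n_v$ a ``long'' variable and put $\sigma_v=1$ if it comes from a factor \eqref{eq:A}. We call it ``short'' and put $\sigma_v=-1$ if it comes from a mollifier. Let $V^+$ be the set of $v$ for which the term contains $n_v^{-it}$, and $V^-$ the set for which it contains $n_v^{it}$. Each of these sets indexes $r$ long and $r$ short variables. For $v\in V^+$ the coefficient $\beta_v$ of $n_v$ is $\lambda_{f_v}$ or $\mu_{f_v}$, and for $v\in V^-$ it is the complex conjugate. Put
\[Q_j=\prod_{\nu\in I}q_{j\nu},\qquad n^+=Q_i\prod_{v\in V^+}n_v,\qquad n^-=Q_j\prod_{v\in V^-}n_v.\]
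Then
\begin{equation}
  \label{eq:expansion}
  \langle P_i,P_j\rangle=\sum_{(n_v)}\Psi\left(T\log\frac{n^+}{n^-}\right)\prod_v\frac{\beta_v(n_v)}{\sqrt{n_v}}\,w_v\left(\frac{\log n_v}{\Lc}\right)=\Dc_{ij}+\Ec_{ij},
\end{equation}
where $\Dc_{ij}$ collects the terms with $n^+=n^-$ and $\Ec_{ij}$ the others.

To compute $\Dc_{ij}$ we use the Fourier representation of the weights, as is done for smooth sieve weights in Appendix D of \cite{GT}. Multiply $e^xw_v(x)$ by a fixed smooth function which vanishes for $x\le-1$ and equals one for $x\ge0$. By Fourier inversion
\[w_v(x)=\int\widehat w_v(\xi)e^{-(1+i\xi)x}d\xi\qquad\text{for }x\ge0,\]
where $\widehat w_v(\xi)\ll(1+|\xi|)^{-B}$ with a constant depending only on $B$. Since $\Psi(0)=1$ we find that
\begin{equation}
  \label{eq:Dintegral}
  \Dc_{ij}=\int_{\R^{4r}}Z(\zz)\prod_v\widehat w_v(\xi_v)\,d\xi_v,\qquad z_v=\frac{1+i\xi_v}{\Lc},
\end{equation}
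with
\[Z(\zz)=\sum_{n^+=n^-}\ \prod_v\beta_v(n_v)\,n_v^{-\frac12-z_v}.\]
By the divisor bound this series converges absolutely and it is bounded by a fixed power of $\Lc$. Hence we can restrict \eqref{eq:Dintegral} to $\max|\xi_v|\le\sqrt\Lc$ with an error $o(1)$. In this range $\zz\to0$ uniformly.

The series has an Euler product $Z(\zz)=\prod_pZ_p(\zz)$. Let $E_{f,p}(u)=\sum_k\lambda_f(p^k)u^k$ and let $k_p$ be the exponent of $p$ in $Q_i/Q_j$. Then $Z_p(\zz)$ is the mean value over the circle $|x|=1$ of
\begin{equation}
  \label{eq:local}
  x^{k_p}\prod_{v\in V^+}E_{f_v,p}\left(xp^{-\frac12-z_v}\right)^{\sigma_v}\prod_{v\in V^-}E_{\overline f_v,p}\left(\overline xp^{-\frac12-z_v}\right)^{\sigma_v}.
\end{equation}
Put
\[U_p^+=\sum_{v\in V^+}\sigma_v\lambda_{f_v}(p)p^{-\frac12-z_v},\qquad U_p^-=\sum_{v\in V^-}\sigma_v\overline{\lambda_{f_v}(p)}p^{-\frac12-z_v}.\]
We have $k_p=0$ for all but finitely many $p$. For these primes \eqref{eq:euler} shows that $Z_p(\zz)=1+U_p^+U_p^-+O(p^{-3/2})$, uniformly in $\Re z_v\ge0$. Therefore the product
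\[Z^*(\zz)=\prod_pZ_p(\zz)\exp(-U_p^+U_p^-)\]
converges uniformly and is continuous in $\Re z_v\ge0$. We sum $U_p^+U_p^-$ over $p$ by \eqref{eq:primes} and obtain, as $\zz\to0$,
\begin{equation}
  \label{eq:Zasymptotic}
  Z(\zz)=(Z_0+o(1))\prod_{\substack{v\in V^+,\ v'\in V^-\\ f_v=f_{v'}}}(z_v+z_{v'})^{-\sigma_v\sigma_{v'}}.
\end{equation}
To describe the constant, let $\sigma^\pm(f)$ be the sum of $\sigma_v$ over those $v\in V^\pm$ with $f_v=f$. Then
\[Z_0=Z^*(0)\exp\Big(\sum_{f,f'}\sigma^+(f)\sigma^-(f')c(f,f')\Big).\]
The product in \eqref{eq:Zasymptotic} equals $\Lc^{\ell}H(\xi)$, where
\[\ell=\sum_f\sigma^+(f)\sigma^-(f),\qquad H(\xi)=\prod(2+i\xi_v+i\xi_{v'})^{-\sigma_v\sigma_{v'}},\]
the last product being over the same pairs. Note that $|H(\xi)|\le(2+\sum|\xi_v|)^{16}$.

The numbers $\sigma^\pm(f)$ can be read off from \eqref{eq:type}. For $\nu\notin I$ the long and the short variable lie in the same set $V^\pm$, so their signs cancel. For $\nu\in I$ the polynomial $P_i$ contributes $-1$ to $\sigma^+(f_{i\nu})$ and $1$ to $\sigma^-(f_{i\nu})$, while $\overline P_j$ contributes $1$ to $\sigma^+(f_{j\nu})$ and $-1$ to $\sigma^-(f_{j\nu})$. There are three cases.

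Suppose first that $i=j$. Then all the $\sigma^\pm(f)$ and all the $k_p$ vanish. At $\zz=0$ the expression \eqref{eq:local} is identically one and $U_p^\pm=0$. Hence $Z^*(0)=1$, $Z_0=1$ and $\ell=0$, so that
\[|\Dc_{jj}|\le\int|H(\xi)|\prod_v|\widehat w_v(\xi_v)|\,d\xi_v+o(1).\]
The integral does not involve the $L$-functions, and it is bounded by an absolute constant $C_1$.

Suppose next that $i\ne j$ and $I$ is empty. For the same reasons $Z_0=1$. Now the product in \eqref{eq:Zasymptotic} is empty, because $L_i$ and $L_j$ are disjoint. Hence $\Dc_{ij}=\prod_vw_v(0)+o(1)=1+o(1)$.

Finally, if $i\ne j$ and $I$ is not empty, then $\ell=-2|I|$ and so $\Dc_{ij}=o(1)$.

These computations establish

\begin{lemma}\label{lemma:diagonal}
  Uniformly in the weights we have $|\Dc_{jj}|\le C_1+o(1)$ with $C_1$ absolute, and $\Dc_{ij}=e_I+o(1)$ for $i\ne j$.
\end{lemma}

Proposition \ref{prop:mean}, and with it Theorem \ref{thm:points}, will follow once we know that $\Ec_{ij}=o(1)$. This is proved in Sections \ref{section:offdiagonal}--\ref{section:completing}. First we derive the results about zeros from Theorem \ref{thm:points}.

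\section{Spacing the Simple Zeros of $\zeta(s)$}
\label{section:spacing}

Let $N(X)$ be the number of zeros of $\zeta(s)$ with $0<\gamma\le X$. We use two classical facts. First, for large $X$ at least $\frac25N(X)$ of these zeros are simple and on the critical line (Theorem 1 of \cite{C}). Second,
\begin{equation}
  \label{eq:fujii}
  \int_{T/2}^{3T}\left(N(t+2/\Lc)-N(t)\right)^2dt\ll T.
\end{equation}
This follows from the Riemann--von Mangoldt formula and Fujii's estimate
\[\int_0^X(S(t+h)-S(t))^2dt\ll X\log(3+h\log X),\qquad0\le h\le1,\]
for the argument function $S(t)$, see \cite{F} and \S9.25 of \cite{T}.

\begin{lemma}\label{lemma:spacing}
  There is an absolute constant $\delta_0>0$ such that for every large $X$ one can find $T\in\{X/4,X/2\}$ and a spaced set $\Sc\subset[T,2T]$ of ordinates of simple critical zeros of $\zeta(s)$ with $|\Sc|\ge\delta_0T\log T$.
\end{lemma}
\begin{proof}
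  Since $N(X/4)\sim\frac14N(X)$ and $\frac14<\frac25$, for one of the two values of $T$ the segment $(T,2T]$ contains $\gg T\Lc$ ordinates of simple critical zeros. Cover it by consecutive half-open intervals of length $1/\Lc$, and let $\nu_k$ be the number of such ordinates from $(T,2T]$ in the $k$-th interval. By \eqref{eq:fujii} we have $\sum\nu_k^2\ll T\Lc$, so by Cauchy's inequality $\nu_k\ge1$ for $\gg T\Lc$ indices $k$. At least half of these indices have the same parity. We take one ordinate from each of the corresponding intervals.
\end{proof}

Stronger, explicit results on well-separated zeros have been obtained by Lamzouri \cite{La}.

\section{Conclusion}
\label{section:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
  Let $X$ be large in terms of $\Kc$, and take $T$ and $\Sc$ from Lemma \ref{lemma:spacing}. The functions $L_K$ with $K\in\Kc$ are admissible and pairwise disjoint. If $t\in\Sc$ and $L_K(\frac12+it)\ne0$, then by \eqref{eq:factor} the point $\frac12+it$ is a simple zero of $\zeta_K(s)$. Hence Theorem \ref{thm:points} and \eqref{eq:count} give
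  \[N_K^*(X)\ge c_0\delta_0^2\,T\log T\ge\tfrac15c_0\delta_0^2\,N_K(X)\]
  for all $K\in\Kc$ with at most $C_0/\delta_0$ exceptions.
\end{proof}

For the other results it is convenient to have a property which survives repeated applications of Theorem \ref{thm:points}.

\begin{definition}
  A set $\Tc\subset\R$ is ``thick'' if there is a $\delta>0$ such that, for a sequence of $T$ tending to infinity, $\Tc\cap[T,2T]$ contains a spaced set of at least $\delta T\log T$ points. For an $L$-function $L$ we put $\Tc(L)=\{t\in\Tc:L(\frac12+it)\ne0\}$.
\end{definition}

\begin{lemma}\label{lemma:thick}
  Let $\Fc$ be a family of pairwise disjoint admissible functions, or the family of all $L(s,\chi)$ with $\chi$ primitive and non-principal. If $\Tc$ is thick, then so is $\Tc(L)$ for all but finitely many $L\in\Fc$.
\end{lemma}
\begin{proof}
  In the first case take any finite set of more than $C_0/\delta$ members of $\Fc$. For each large $T$ of the sequence one of them satisfies \eqref{eq:points}. Some member $L$ does so along a subsequence, and then $\Tc(L)$ is thick. So at most $C_0/\delta$ members of $\Fc$ fail.

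  In the second case, if infinitely many characters failed, we could group them into disjoint pairs. The products $L(s,\chi)L(s,\chi')$ would be pairwise disjoint and admissible, and all of them would fail, contrary to the first case.
\end{proof}

By Lemma \ref{lemma:spacing} the set $\Tc_0$ of ordinates of simple critical zeros of $\zeta(s)$ is thick. Corollary \ref{cor:products} follows at once. For its first statement we apply Lemma \ref{lemma:thick} to $\Tc_0$ and the family of holomorphic newforms. For the second we start from $\zeta(s)$ and apply the lemma $n-1$ times, adjoining a new character each time.

\begin{proof}[Proof of Theorem \ref{thm:quartic}]
  Write $\zeta_k(s)=\zeta(s)L(s,\chi_k)$. For all but finitely many $k$ the set $\Tc_k=\Tc_0(L(s,\chi_k))$ is thick, and it consists of ordinates of simple critical zeros of $\zeta_k(s)$. Fix such a field $k$.

  If $K\supset k$ is quartic, then $\zeta_K(s)/\zeta_k(s)$ is the Artin $L$-function of the representation induced from the quadratic character $\psi$ of $K/k$. If this representation is irreducible, the $L$-function belongs to a newform of weight one or a Maass newform of eigenvalue $1/4$, as in Section \ref{section:introduction}. Otherwise the representation is the sum of two characters $\chi$ and $\chi\chi_k$. These are distinct, and they are non-principal because both restrict to $\psi$. So the $L$-function is admissible. By Frobenius reciprocity the representations induced from $\psi$ and $\psi'$ have a common constituent only if $\psi'$ is $\psi$ or its Galois conjugate, and then the two quartic fields are isomorphic. Now apply Lemma \ref{lemma:thick} to $\Tc_k$.

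  If $K\supset k$ is normal with group $S_3$, then $\zeta_K(s)=\zeta_k(s)L_{K'}(s)^2$, where $K'$ is a cubic subfield of $K$. Different fields $K$ have non-isomorphic cubic subfields, so Lemma \ref{lemma:thick} applies again.
\end{proof}

\section{Preparing the Off-diagonal Terms}
\label{section:offdiagonal}

We return to the sum $\Ec_{ij}$ in \eqref{eq:expansion}. Call a smooth function $W$ ``flat'' on the box $\prod[N_v,2N_v]$ if it is supported there and each partial derivative satisfies $\partial^\alpha W\ll_\alpha\prod N_v^{-\alpha_v}$.

Fix the short variables. There are at most $T^{4\eta}$ choices, and the factors which they contribute to \eqref{eq:expansion} are bounded. Then $n^+$ is $k$ times a product of $r$ long variables and $n^-$ is $l$ times the product of the other $r$, where $k,l$ are positive integers with
\begin{equation}
  \label{eq:kl}
  k,l\ll T^{2\eta}.
\end{equation}
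By a smooth partition of unity we confine the long variables to one of $O(\Lc^4)$ boxes $\prod[N_v,2N_v]$ with
\begin{equation}
  \label{eq:upper}
  N_v\le T^{d/2+\eta}.
\end{equation}
As $rd=2$, we always have $n^\pm\ll T^{1+4\eta}$.

By the rapid decay of $\Psi$, the terms with $|\log(n^+/n^-)|>T^{\eta-1}$ contribute $O(T^{-1})$ even when taken in absolute value. In any other off-diagonal term the difference $h=n^+-n^-$ satisfies
\[1\le|h|\ll n^-T^{\eta-1}\ll T^{5\eta}.\]
In particular $n^+\asymp n^-\gg T^{1-\eta}$. Thus, with a total error $O(T^{-1})$, we may keep only the boxes in which
\begin{equation}
  \label{eq:Y}
  n^+\asymp n^-\asymp Y\quad\text{for some }Y\text{ with }T^{1-\eta}\ll Y\ll T^{1+4\eta},
\end{equation}
and in these boxes exactly the terms with
\begin{equation}
  \label{eq:h}
  1\le|h|\le T^{6\eta}.
\end{equation}

Fix $h$ as well. The argument of $\Psi$ is now $u(n^-)$, where $u(x)=T\log(1+h/x)$. For $x\asymp Y$ we have $x^mu^{(m)}(x)\ll T|h|/x\ll|u(x)|$ for every $m$. Since $\Psi$ is a Schwartz function, the $m$-th derivative of $\Psi(u(x))$ is $O(x^{-m})$. Moreover the product of $N_v^{-1/2}$ over the long variables is $\ll\sqrt{kl}/Y\ll T^{-1+3\eta}$. So the smooth factors in \eqref{eq:expansion}, together with the partition of unity, make up $T^{-1+3\eta}$ times a flat function. Counting the short variables, the boxes and the shifts, we obtain

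\begin{lemma}\label{lemma:reduction}
  We have $\Ec_{ij}\ll T^{-1+14\eta}\max|\Bc|+T^{-1}$, where $\Bc$ runs over sums of the form
  \begin{equation}
    \label{eq:B1}
    \Bc=\sum_{km-ln=h}\lambda_f(m)\overline{\lambda_{f'}(n)}\,W(m,n)
  \end{equation}
  if $r=1$, and
  \begin{equation}
    \label{eq:B2}
    \Bc=\sum_{kn_1n_2-ln_3n_4=h}\chi_1(n_1)\chi_2(n_2)\overline{\chi_3(n_3)\chi_4(n_4)}\,W(n_1,n_2,n_3,n_4)
  \end{equation}
  if $r=2$. Here the forms and characters are constituents of $L_i$ or $L_j$, the function $W$ is flat uniformly in the weights, and \eqref{eq:kl}--\eqref{eq:h} hold. In \eqref{eq:B2} we have $\chi_1\ne\chi_2$.
\end{lemma}

The last assertion holds because the long variables indexed by $V^+$ belong to $f_{i\nu}$ for $\nu\notin I$ and to $f_{j\nu}$ for $\nu\in I$, and these two constituents are distinct.

\section{Convolution Sums for Cusp Forms}
\label{section:cusp}

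For \eqref{eq:B1} we quote Theorem 1 of Harcos \cite{H}, in the special case of a flat weight.

\begin{proposition}[Harcos]\label{prop:harcos}
  Let $\lambda,\lambda'$ be the normalized Fourier coefficients of two holomorphic or Maass cusp forms of arbitrary level and nebentypus. Let $k,l,h$ be positive integers with $(k,l)=1$. Let $W$ be flat on $[N_1,2N_1]\times[N_2,2N_2]$, and suppose that $X_1=kN_1\ge1$ and $X_2=lN_2\ge1$. Then
  \[\sum_{km-ln=h}\lambda(m)\lambda'(n)W(m,n)\ll(kl)^{-\frac1{10}}(X_1+X_2)^{\frac1{10}}(X_1X_2)^{\frac25+\varepsilon},\]
  where the constant depends only on $\varepsilon>0$, the two forms and the constants in the definition of flatness.
\end{proposition}

The numbers $\overline{\lambda_{f'}(n)}$ are the coefficients of the dual newform. The sum \eqref{eq:B1} is empty unless $(k,l)$ divides $h$, and in that case we divide the equation by $(k,l)$. If $h<0$ we interchange the two variables. Proposition \ref{prop:harcos} then applies with $X_1\asymp X_2\asymp Y/(k,l)$, and it gives $\Bc\ll Y^{9/10+\eta}$. By \eqref{eq:Y} this proves

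\begin{lemma}\label{lemma:cusp}
  The sums \eqref{eq:B1} satisfy $\Bc\ll T^{9/10+5\eta}$.
\end{lemma}

\section{Convolution Sums for Characters}
\label{section:characters}

The sum \eqref{eq:B2} is of additive divisor type, and we treat it by Poisson summation and Kloosterman sums, an approach which goes back to Estermann. There will be no main term. The reasons are that $\chi_1\ne\chi_2$ and that all four variables have nearly the same size. Indeed, by \eqref{eq:kl}--\eqref{eq:Y},
\begin{equation}
  \label{eq:balanced}
  T^{\frac12-4\eta}\ll N_v\le T^{\frac12+\eta},\qquad kN_1N_2\asymp lN_3N_4.
\end{equation}

Let $q$ be the product of the four conductors. Fix $n_3\in[N_3,2N_3]$ and the class $a_4$ of $n_4$ modulo $q$, and put
\[R=ln_3q,\qquad h'=h+ln_3a_4,\qquad D=(h',R).\]
Since $(h',ln_3)=(h,ln_3)$, we have
\begin{equation}
  \label{eq:RD}
  T^{\frac12-4\eta}\ll R\ll T^{\frac12+3\eta},\qquad D\le|h|q\ll T^{6\eta}.
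\end{equation}
The equation in \eqref{eq:B2} has an integer solution $n_4\equiv a_4\pmod q$ if and only if $kn_1n_2\equiv h'\pmod R$. The weight of this solution is $W_0(n_1,n_2)$, where
\[W_0(x_1,x_2)=W\Big(x_1,x_2,n_3,\frac{kx_1x_2-h}{ln_3}\Big).\]
The function $W_0$ is flat, because $kx_1x_2/ln_3\asymp N_4$ by \eqref{eq:balanced}. By Poisson's formula the sum over $n_1,n_2$ is equal to
\begin{equation}
  \label{eq:poisson}
  \frac1{R^2}\sum_{m_1,m_2\in\Z}\Sigma(m_1,m_2)\,\widehat W_0\left(\frac{m_1}{R},\frac{m_2}{R}\right),
\end{equation}
where
\[\Sigma(m_1,m_2)=\sum_{\substack{a_1,a_2\bmod R\\ ka_1a_2\equiv h'\bmod R}}\chi_1(a_1)\chi_2(a_2)\,e\left(\frac{a_1m_1+a_2m_2}{R}\right)\]
and the Fourier transform satisfies
\begin{equation}
  \label{eq:decay}
  \widehat W_0\left(\frac{m_1}{R},\frac{m_2}{R}\right)\ll N_1N_2\Big(1+\frac{|m_1|N_1}{R}\Big)^{-2}\Big(1+\frac{|m_2|N_2}{R}\Big)^{-2}.
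\end{equation}

\begin{lemma}\label{lemma:complete}
  We have $\Sigma(0,0)=0$. If $(m_1,m_2)\ne(0,0)$, then
  \[\Sigma(m_1,m_2)\ll R^{\frac12+\eta}D^{\frac32}(|m_1|+|m_2|)^{\frac12}.\]
\end{lemma}
\begin{proof}
  For each unit $u$ modulo $R$ the map $(a_1,a_2)\mapsto(ua_1,\overline ua_2)$ permutes the solutions of the congruence. Averaging over $u$ we get
  \begin{equation}
    \label{eq:average}
    \Sigma(m_1,m_2)=\frac1{\varphi(R)}\sum_{\substack{a_1,a_2\bmod R\\ ka_1a_2\equiv h'\bmod R}}\chi_1(a_1)\chi_2(a_2)\Kl_\psi(a_1m_1,a_2m_2;R),
  \end{equation}
  where $\psi=\chi_1\overline\chi_2$ and
  \[\Kl_\psi(m,n;R)=\sum_{\substack{u\bmod R\\(u,R)=1}}\psi(u)\,e\left(\frac{mu+n\overline u}{R}\right).\]
  As $\chi_1,\chi_2$ are distinct primitive characters, $\psi$ is non-principal modulo $R$. Hence $\Kl_\psi(0,0;R)=0$, which gives the first assertion.

  Next we expand $\psi$ into additive characters modulo $q$. This expresses $\Kl_\psi(m,n;R)$ as a combination, with bounded coefficients, of the $q$ classical Kloosterman sums $\Kl(m+xR/q,n;R)$, $0\le x<q$. The number $(m+xR/q,n,R)$ divides $q(m,n,R)$. So Weil's bound (Corollary 11.12 of \cite{IK}) yields
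  \[\Kl_\psi(m,n;R)\ll\tau(R)\,(m,n,R)^{\frac12}R^{\frac12}.\]
  For every solution of the congruence, both $(ka_1,R)$ and $(ka_2,R)$ divide $D$. Consequently $(a_1m_1,a_2m_2,R)\le D(|m_1|+|m_2|)$. It also follows that each $a_1$ occurs in at most $D$ solutions, so \eqref{eq:average} has at most $DR$ terms. Since $\tau(R)R/\varphi(R)\ll R^\eta$, the second assertion follows.
\end{proof}

By \eqref{eq:balanced} and \eqref{eq:RD} we have $R/N_1,R/N_2\ll T^{7\eta}$. Hence Lemma \ref{lemma:complete} and \eqref{eq:decay} show that \eqref{eq:poisson} is
\[\ll N_1N_2R^{-\frac32+\eta}D^{\frac32}\Big(1+\frac R{N_1}\Big)^{\frac32}\Big(1+\frac R{N_2}\Big)^{\frac32}\ll T^{1+32\eta}R^{-\frac32+\eta}.\]
Here $R\asymp lN_3$, and there are $O(N_3)$ choices of $n_3$ and $a_4$. Since $N_3R^{-3/2+\eta}\ll R^{-1/2+\eta}\ll T^{-1/4+3\eta}$, we conclude

\begin{lemma}\label{lemma:characters}
  The sums \eqref{eq:B2} satisfy $\Bc\ll T^{3/4+35\eta}$.
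\end{lemma}

\section{Completing the Proof}
\label{section:completing}

Recall that $\eta=1/400$. Lemmas \ref{lemma:reduction}, \ref{lemma:cusp} and \ref{lemma:characters} give
\[\Ec_{ij}\ll T^{-\frac1{10}+19\eta}+T^{-\frac14+49\eta}\ll T^{-\frac1{20}},\]
uniformly in the weights. Together with \eqref{eq:expansion} and Lemma \ref{lemma:diagonal} this proves Proposition \ref{prop:mean}. Proposition \ref{prop:sieve} follows by Section \ref{section:meanvalues}, Theorem \ref{thm:points} by Section \ref{section:method}, and the remaining results by Section \ref{section:conclusion}.

The constants in the off-diagonal estimates depend on the $L$-functions, but they affect only the threshold $T_0$. The constants $c$ and $J_0$ are determined by $C_1$, $\delta_0$ and the fixed auxiliary functions, and so they are absolute.

\end{document}
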